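\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,hyperref}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\newcommand{\An}{\mathcal A}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Stable blow-up for NLS in high dimensions]{Blow-up for the focusing nonlinear Schr\"odinger equation in high dimensions: \\ Stable self-similar profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing nonlinear Schr\"odinger equation (NLS)
$$i\partial_t\psi+\Delta\psi+|\psi|^{p-1}\psi=0,\qquad x\in\R^d,$$
with a fixed odd power $p\ge3$, for instance the cubic equation. In every sufficiently large dimension we construct a self-similar blow-up solution and prove that it is asymptotically stable, with no symmetry assumption. It describes the blow-up of an open set of initial data in a Sobolev space. The profile is found by treating the scaling exponent as an unknown, constructing a curve of outgoing solutions, and applying the intermediate value theorem. As $d\to\infty$, the profile becomes explicit and the eigenvalue problem becomes hypergeometric. Two eigenvalues not due to symmetries tend to zero, at the rates $d^{-1}$ and $d^{-2}$, and we show that both are negative.
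\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Our subject is the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{E:NLS}
i\partial_t\psi+\Delta\psi+|\psi|^{p-1}\psi=0,\qquad x\in\R^d,
\end{equation}
where $p\ge3$ is a fixed odd integer. Put $a=1/(p-1)$. The rescaling $\psi\mapsto\lambda^{2a}\psi(\lambda^2t,\lambda x)$ maps solutions to solutions and preserves the $\dot H^{\sigma_c}$ norm, where $\sigma_c=\frac d2-2a$. The equation is mass supercritical if $\sigma_c>0$ and energy supercritical if $\sigma_c>1$.

For $\mu\in\C$ with $\Re\mu=a$, the substitution
\begin{equation}\label{E:variables}
\psi(t,x)=(T-t)^{-\mu}v(\tau,y),\qquad \tau=\log\frac{T}{T-t},\qquad y=\frac{x}{\sqrt{T-t}}
\end{equation}
turns \eqref{E:NLS} into
\begin{equation}\label{E:flow}
\partial_\tau v=(A-\mu)v+i|v|^{p-1}v,\qquad A=i\Delta-\tfrac12y\cdot\nabla .
\end{equation}
Self-similar blow-up solutions thus correspond to solutions of the profile equation
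\begin{equation}\label{E:profile}
(A-\mu)Q+i|Q|^{p-1}Q=0 .
\end{equation}
A long-standing conjecture, based on numerical simulation, is that for $\sigma_c>0$ there is a profile which governs the blow-up of an open set of initial data. See \cite{LPSS88,SS99}, and \cite{YRZ19} for the energy supercritical case. We prove this conjecture for all sufficiently large $d$.

Earlier stability results concern $0<\sigma_c\ll1$. In that range Merle, Rapha\"el and Szeftel \cite{MRS10} obtained stable blow-up at the self-similar rate, Bahri, Martel and Rapha\"el \cite{BMR21} constructed exact profiles, and Z.~Li \cite{Li23,Li25} developed their stability theory. Away from that range, profiles have been constructed with computer assistance at particular parameters, notably at and near the 3D cubic equation \cite{DS24,DF24,DL25}. The energy supercritical blow-up solutions of \cite{MRR15,RS09,Li26} are not self-similar. For the \emph{defocusing} equation on $\mathbb T^{12}$ with a large power, stable self-similar blow-up is proved in \cite{OAI26}. To our knowledge, no profile for \eqref{E:NLS} was known to be stable unless $\sigma_c$ is small.

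Our construction follows the scheme of Holmer and Liu \cite{HL17} for the 1D equation with a point nonlinearity. They detach the scaling exponent from $p$, which here means allowing $\Re\mu\neq a$. They then solve for the \emph{outgoing} profiles with special functions, so that a matching condition determines the exponent as a function of the rate of phase rotation. For \eqref{E:profile}, outgoing means that the branch $e^{-i|y|^2/4}|y|^{2\mu-d}$ is absent at infinity. We impose this on the Fourier side. Writing $v(y)=\int e^{iy\cdot\xi}\hat v(\xi)\,d\xi$, define the Banach algebras $\W_N$ and $\An_\delta$ by
$$\|v\|_{\W_N}=\int(1+|\xi|)^N|\hat v|\,d\xi,\qquad \|v\|_{\An_\delta}=\int e^{\delta|\xi|}|\hat v|\,d\xi .$$
We call a solution of \eqref{E:profile} outgoing if it lies in $\An_\delta$ for some $\delta>0$.

In \cite{HL17} the problem is solvable because the nonlinearity sits at one point. Here it becomes solvable as $d\to\infty$. On radial functions,
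\begin{equation}\label{E:Aradial}
A=(i-s)\partial_s+i\eps s\partial_s^2,\qquad s=\frac{|y|^2}{2d},\qquad \eps=\frac2d .
\end{equation}
Since $(1+ib)(i+b)=i(1+b^2)$, equation \eqref{E:profile} with $\eps=0$ has, for every $b>0$, the solution
\begin{equation}\label{E:Qb}
Q_b(s)=\big(a(1+b^2)\big)^a(b+s)^{-\mu_b},\qquad \mu=\mu_b=a(1+ib).
\end{equation}
Functions of this shape also occur as blow-up profiles for the complex Ginzburg--Landau equation \cite{MZ08}. The term of order $\eps$ selects the value
$$b_*=\sqrt{\frac{1+a}{1+3a}}=\sqrt{\frac p{p+2}} .$$

\begin{theorem}[existence of outgoing profiles]\label{T:exist}
There is a compact interval $I$, with $b_*$ in its interior, such that for all large $d$ the following holds. There is a smooth function $\beta:I\to\R$ of size $O(d^{-1})$ such that, for each $b\in I$, equation \eqref{E:profile} with $\mu=\mu_b+\beta(b)$ has a radial solution $Q\in\An_3$ with
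$$\big\|Q-Q_b(|y|^2/2d)\big\|_{\An_3}=O(d^{-1}).$$
The function $\beta$ has exactly one zero $b_d$, and $b_d\to b_*$ as $d\to\infty$.
\end{theorem}

The proof is in \S\ref{S:exist}. From now on $Q$ denotes the profile at $b=b_d$ and $\mu=\mu_{b_d}$, so that $\Re\mu=a$. The linearization of \eqref{E:flow} at $Q$ is
\begin{equation}\label{E:L}
\begin{gathered}
L=A-\mu+K,\qquad Kv=iV_1v+iV_2\bar v,\\
V_1=\tfrac{p+1}2|Q|^{p-1},\qquad V_2=\tfrac{p-1}2|Q|^{p-3}Q^2 .
\end{gathered}
\end{equation}
This operator is real linear, and its spectrum means that of its complexification. Put $\Lambda Q=\mu Q+\frac12y\cdot\nabla Q$. Differentiating the self-similar solution with respect to the blow-up time, the blow-up point and the phase gives
\begin{equation}\label{E:symmetry}
L(\Lambda Q)=\Lambda Q,\qquad L(\partial_jQ)=\tfrac12\partial_jQ,\qquad L(iQ)=0 .
\end{equation}

\begin{theorem}[spectrum of the linearization]\label{T:spectrum}
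There exist $d_0$ and $N_0$, depending only on $p$, such that for $d\ge d_0$ and $N\ge N_0$ the spectrum of $L$ on $\W_N$ in $\Re\lambda\ge-a/2$ consists of five semisimple eigenvalues. Three of them are $1,\frac12,0$, with eigenspaces spanned by the functions in \eqref{E:symmetry}. The other two are negative:
\begin{equation}\label{E:small}
\lambda_0=-\frac{2p(p+2)}{p^2-1}\,\frac{1+o(1)}{d},\qquad
\lambda_2=-\frac{4p(p+1)}{(p-1)^2}\,\frac{1+o(1)}{d^2}
\end{equation}
as $d\to\infty$. The eigenvalue $\lambda_0$ is simple and radial. The eigenspace of $\lambda_2$ is one copy of the spherical harmonics of degree two.
\end{theorem}

We compute the eigenvalues in \S\ref{S:eigen} and finish the proof in \S\ref{S:stability}. For the cubic equation, $\lambda_0\sim-15/(4d)$ and $\lambda_2\sim-12/d^2$. Since $\W_N$ is an algebra on which $e^{it\Delta}$ acts isometrically, \eqref{E:NLS} is locally well-posed there. Our main result is the following.

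\begin{theorem}[stable self-similar blow-up]\label{T:stable}
Let $d\ge d_0$, $N\ge N_0$ and $0<\gamma<|\lambda_2|$. There are $\eta_0,C>0$ such that, if $\eta=\|\psi_0-Q\|_{\W_N}<\eta_0$, then the solution of \eqref{E:NLS} with data $\psi_0$ blows up at a finite time $T$ and has the form
$$\psi(t,x)=\frac{e^{i\theta}}{(T-t)^{\mu}}\,\big(Q+w(t)\big)\Big(\frac{x-x_*}{\sqrt{T-t}}\Big),\qquad \|w(t)\|_{\W_N}\le C\eta\,(T-t)^\gamma,$$
with $|T-1|+|x_*|+|\theta|\le C\eta$. For every $r>N+\frac d2$, these data include a nonempty open subset of $H^r(\R^d)$, and in particular functions in $C_c^\infty(\R^d)$.
\end{theorem}

Its proof occupies the second half of \S\ref{S:stability}. We do not compute $d_0$, and the argument says nothing about low dimensions such as $d=3$. In \S\S\ref{S:Wiener}--\ref{S:eigen}, constants are independent of $d$ and limits are taken as $d\to\infty$.

\section{Wiener algebras and outgoing solutions}\label{S:Wiener}

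This section places the problems in different dimensions on a single Banach space. Let $\chi_\rho$ be the Fourier multiplier by the indicator function of $\{|\xi|\le\rho\}$.

\begin{lemma}\label{L:free}
The formula $e^{\tau A}v(y)=(e^{i(1-e^{-\tau})\Delta}v)(e^{-\tau/2}y)$ defines a strongly continuous contraction semigroup on $\W_N$ and on $\An_\delta$. Its generator is $A$, with domain the set of $v$ for which the distribution $Av$ lies in the same space. For $\rho\ge1$ and $N,\delta>0$,
\begin{align}
\int_0^\infty\|(1-\chi_\rho)e^{\tau A}v\|_{\An_\delta}\,d\tau&\le\frac2{\delta\rho}\|v\|_{\An_\delta},\label{E:tailA}\\
\int_0^\infty\|(1-\chi_\rho)e^{\tau A}v\|_{\W_N}\,d\tau&\le\frac4N\|v\|_{\W_N}.\label{E:tailW}
\end{align}
\end{lemma}

\begin{proof}
The measure $\hat v\,d\xi$ is multiplied by a unimodular function and pushed forward by $\xi\mapsto e^{-\tau/2}\xi$. This gives the first claim. The domain is as stated because $e^{\tau A}v-v=\int_0^\tau e^{\tau'A}Av\,d\tau'$ for every tempered distribution $v$. For a weight $m(|\xi|)$, the left sides above equal
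$$\int_{|\xi|>\rho}|\hat v(\xi)|\int_\rho^{|\xi|}m(r)\,\frac{2\,dr}{r}\,d\xi .$$
Now use $1/r\le1/\rho$ for \eqref{E:tailA} and $1/r\le2/(1+r)$ for \eqref{E:tailW}.
\end{proof}

Let $X_\delta=L^1((0,\infty),e^{\delta\sqrt k}dk)$, where $k$ stands for $|\xi|^2$. Let $\omega$ be uniformly distributed on $S^{d-1}$, and let $Y$ be a real homogeneous harmonic polynomial of degree $\ell$ with $\E\,Y(\omega)^2=1$. For $h\in X_\delta$ set
$$\J_d^Yh(y)=(-i)^\ell\int_0^\infty\E\big[Y(\omega)e^{i\sqrt k\,\omega\cdot y}\big]h(k)\,dk .$$
For $Y=1$ we write $\J_d$. It is an isometry from $X_\delta$ onto the radial functions in $\An_\delta$. The Hecke--Bochner identity \cite[Ch.~IV]{SW71} states that
\begin{equation}\label{E:Bochner}
\J^Y_dh(y)=c_{d,\ell}\,Y(y)\,\J_{d+2\ell}(k^{\ell/2}h)(|y|),\qquad c_{d,\ell}>0 .
\end{equation}
The kernel of $\J_d^Y$ is real, so $\J_d^Y$ commutes with complex conjugation.

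Under $\J_d^Y$ the semigroup and its generator become
\begin{equation}\label{E:Ak}
e^{\tau A}h(k)=e^\tau e^{-ik(e^\tau-1)}h(e^\tau k),\qquad Ah=(kh)'-ikh .
\end{equation}
These depend on neither $d$ nor $\ell$. The solutions of $Ah=\nu h$ are the multiples of $k^{\nu-1}e^{ik}$. This is the incoming wave, and it is not in $X_\delta$. Consequently $D(A)=\{h\in X_\delta:Ah\in X_\delta\}$, which we equip with the graph norm. By Lemma \ref{L:free}, for $\Re\nu>0$ the outgoing resolvent satisfies
\begin{equation}\label{E:resolvent}
\|(\nu-A)^{-1}\|\le\frac1{\Re\nu},\qquad \|(1-\chi_\rho)(\nu-A)^{-1}\|\le\frac2{\delta\rho}
\end{equation}
on $X_\delta$, where $\chi_\rho$ is now the indicator of $k\le\rho^2$.

The dimension enters only through products. For $V,h\in X_\delta$ we have
$$(\J_dV)(\J_d^Yh)=\J_d^Y(V*_{d,\ell}h),$$
where, for every test function $\Theta$,
\begin{equation}\label{E:conv}
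\begin{gathered}
\int(V*_{d,\ell}h)\,\Theta\,dk=\iint V(k')h(k)\,\E\Big[\Theta(k'')\big(x+it_2\sqrt{1-x^2}\big)^\ell\Big]dk\,dk',\\
k''=k+k'+2t_1\sqrt{kk'},\qquad x=\frac{\sqrt k+t_1\sqrt{k'}}{\sqrt{k''}} .
\end{gathered}
\end{equation}
Here $t_1$ and $t_2$ are the first coordinates of independent uniform points on $S^{d-1}$ and $S^{d-2}$.

To see this, add frequencies $\xi,\xi'$ with $|\xi|^2=k$, $|\xi'|^2=k'$ and independent uniform directions. Then $k''=|\xi+\xi'|^2$, and $x$ is the cosine of the angle between $\xi$ and $\xi+\xi'$. The average of $Y(R\omega)Y(R\omega')$ over rotations $R$ is the normalized Gegenbauer polynomial at $x=\omega\cdot\omega'$. By Laplace's formula \cite{Mul66}, that polynomial equals $\E(x+it_2\sqrt{1-x^2})^\ell$.

For $\ell=0$ we write $*_d$. This is the radial convolution of Kingman \cite{Kin63}. We define $*_{\infty,\ell}$ by putting $t_1=t_2=0$. Thus $*_\infty$ is the usual convolution on the half-line, and
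\begin{equation}\label{E:convinf}
k^{\ell/2}(V*_{\infty,\ell}h)=V*_\infty(k^{\ell/2}h).
\end{equation}
Since $\sqrt{k''}\le\sqrt k+\sqrt{k'}$, we have $\|V*_{d,\ell}h\|\le\|V\|\|h\|$ in $X_\delta$ for all $d\le\infty$ and all $\ell$.

\begin{lemma}\label{L:conv}
Fix $V\in X_\delta$ and $\rho\ge1$, and let $C_{d,\ell}h=V*_{d,\ell}(\chi_\rho h)$. For each $\ell$, the operator $C_{\infty,\ell}$ is compact on $X_\delta$, and $C_{d,\ell}\to C_{\infty,\ell}$ in norm. Moreover $\|C_{d,\ell}\|\to0$ as $\min(d,\ell)\to\infty$.
\end{lemma}

\begin{proof}
By density we may assume $V\in C_c^\infty((0,\infty))$. Choose $t_0\in(0,\frac12)$ so small that, for $k\le\rho^2$ and $|t_1|\le t_0$, the map $k'\mapsto k''$ has derivative at least $\frac12$ on an interval containing the support of $V$. For fixed $(k,t_1,t_2)\in[0,\rho^2]\times[-t_0,t_0]^2$, the $k'$ integral in \eqref{E:conv} is then the pairing of $\Theta$ with an element of $X_\delta$. This element depends continuously on $(k,t_1,t_2)$.

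At $t_1=t_2=0$ these elements form a compact set, so $C_{\infty,\ell}$ is compact. Since $\E t_1^2=1/d$ and $\E t_2^2=1/(d-1)$, both variables tend to zero in probability. Uniform continuity then gives the convergence in norm.

Finally, $1-x^2=k'(1-t_1^2)/k''$ is bounded below on the same set. Hence $|x+it_2\sqrt{1-x^2}|\le1-c$ there, for some $c>0$, and $\|C_{d,\ell}\|\lesssim(1-c)^\ell+d^{-1}$.
\end{proof}

In particular, if $f_d\to f$ and $g_d\to g$ in $X_\delta$, then $f_d*_dg_d\to f*_\infty g$. Given $q\in X_\delta$ and $\mu$, form $V_1,V_2$ as in \eqref{E:L}, using $*_d$ products of $q$ and $\bar q$. This is possible because $p$ is odd. Set
$$L_{d,\ell}=A-\mu+K_{d,\ell},\qquad K_{d,\ell}h=iV_1*_{d,\ell}h+iV_2*_{d,\ell}\bar h .$$
For $d<\infty$ this is the linearization at $\J_dq$, acting on the range of $\J_d^Y$.

\begin{lemma}\label{L:perturb}
Let $L_{d,\ell}$ be formed from $q^{(d)}$ and $\mu^{(d)}$, where $q^{(d)}\to q^{(\infty)}$ in $X_\delta$, $\mu^{(d)}\to\mu^{(\infty)}$ and $\Re\mu^{(d)}=a$.
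\begin{enumerate}
\item[(i)] For $\Re\lambda>-a$, the operator $\lambda-L_{\infty,\ell}$ is Fredholm of index zero. The spectrum in this half-plane consists of isolated eigenvalues of finite algebraic multiplicity.
\item[(ii)] For each $\ell$, $L_{d,\ell}\to L_{\infty,\ell}$ in norm as operators $D(A)\to X_\delta$. Let $S$ be a closed subset of $\{\Re\lambda\ge-a/2\}$ which avoids the spectrum of $L_{\infty,\ell}$. Then $S$ avoids the spectrum of $L_{d,\ell}$ for large $d$, and the resolvents converge in norm, uniformly on $S$.
\item[(iii)] If $\min(d,\ell)$ is large, $L_{d,\ell}$ has no spectrum in $\Re\lambda\ge-a/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_\lambda$ be the resolvent of the complexification of $A-\mu^{(\infty)}$. It obeys \eqref{E:resolvent} with $\Re\nu=\Re\lambda+a$. Write $K_\infty=K_{\infty,\ell}$ and split $R_\lambda=\chi_\rho R_\lambda+(1-\chi_\rho)R_\lambda$. By Lemma \ref{L:conv} and \eqref{E:resolvent}, $K_\infty R_\lambda$ is compact, and $(L_{d,\ell}-L_{\infty,\ell})R_\lambda\to0$ in norm, uniformly in $\Re\lambda\ge-a/2$. The resolvent of $L_{\infty,\ell}$ is $R_\lambda(1-K_\infty R_\lambda)^{-1}$, so the analytic Fredholm theorem gives (i).

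As $|\lambda|\to\infty$ in $\Re\lambda\ge-a/2$, the operators $R_\lambda$ are bounded and tend to zero on the domain, hence strongly. Since $K_\infty\chi_\rho$ is compact, $\|R_\lambda K_\infty\chi_\rho\|\to0$. The same splitting then gives $\|(K_\infty R_\lambda)^2\|\to0$. Thus $(1-K_\infty R_\lambda)^{-1}$ is bounded on $S$, and a Neumann series proves (ii).

For (iii), take first $\rho$ and then $\min(d,\ell)$ large. By \eqref{E:resolvent} and the last claim of Lemma \ref{L:conv},
$$\|(K_{d,\ell}+\mu^{(\infty)}-\mu^{(d)})R_\lambda\|<1$$
throughout the half-plane.
\end{proof}

We shall use two further maps. Each sends $f$ to $\E[\vartheta^{-1}f(\cdot/\vartheta)]$ for a positive random variable $\vartheta$.

First let $\vartheta=|\mathbf g|^2/d$, with $\mathbf g$ a standard Gaussian vector in $\R^d$, and call the map $G_d$. Since $\E\,e^{i\sqrt{k/d}\,\mathbf g\cdot y}=e^{-ks}$, we have, as in Schoenberg's theory of radial positive definite functions \cite{Sch38},
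\begin{equation}\label{E:G}
\J_dG_df(y)=\J_\infty f(|y|^2/2d),\qquad \J_\infty f(s):=\int_0^\infty e^{-ks}f(k)\,dk .
\end{equation}
For $c>0$ we have $\delta\sqrt{k\vartheta}\le ck+\delta^2\vartheta/(4c)$. Each exponential moment of $\vartheta$ is bounded for large $d$, and $\vartheta\to1$ in probability. Hence $G_d:L^1(e^{ck}dk)\to X_\delta$ is uniformly bounded for large $d$ and converges strongly to the inclusion.

Second, for $n\in\{d+2,d+4\}$ let $\vartheta=\omega_1^2+\dots+\omega_d^2$, with $\omega$ uniform on $S^{n-1}$, and call the map $T_n$. Restricting $\J_nf$ from $\R^n$ to $\R^d$ gives $\J_dT_nf$. Since $\vartheta\le1$ and $\E\vartheta=d/n$, the maps $T_n$ are contractions on $X_\delta$ and converge strongly to the identity. Applying \eqref{E:Bochner} with $\ell=1$, for which $c_{d,1}=1/d$, gives $\partial_s\J_df=-\J_{d+2}(kf)$. Thus
\begin{equation}\label{E:B}
i\partial_s\J_df=\J_dB_df,\qquad B_df=-iT_{d+2}(kf).
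\end{equation}
For $\delta'<\delta$, the maps $B_d:X_\delta\to X_{\delta'}$ are uniformly bounded and converge strongly to $B_\infty=-ik$.

\section{The hypergeometric problem at $d=\infty$}\label{S:limit}

We now solve the limiting linear problem. Let $\mathcal H$ be the class of functions holomorphic in $\Re s>0$ and $C^\infty$ on $\Re s\ge0$. The Laplace transform $\J_\infty:X_\delta\to\mathcal H$ is injective. It turns $*_\infty$ into multiplication and, by \eqref{E:Ak}, turns $A$ into $(i-s)\partial_s$.

Fix $b>0$ and write $z=b+s$. For $\Re\nu>0$,
$$z^{-\nu}=\J_\infty\big(k^{\nu-1}e^{-bk}/\Gamma(\nu)\big).$$
Hence every function $z^{-\nu}\log^jz$ is the transform of an element of $D(A)$. Define $q_b$ and $r_b$ by
$$\J_\infty q_b=Q_b,\qquad \J_\infty r_b=isQ_b'' .$$
In this section $L_{\infty,\ell}$ is formed from $q_b$ and $\mu_b$, and we write $L_b=L_{\infty,0}$.

Represent $f\in X_\delta$ by $\varphi=\J_\infty f/Q_b$. Since $(p-1)|Q_b|^{p-1}=(1+b^2)/z$, the operator $L_b$ becomes, for real $s$,
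\begin{equation}\label{E:M}
\mathcal M\varphi=(i-s)\varphi'+\frac{i(1+b^2)}z\Re\varphi .
\end{equation}
The real and imaginary parts of $\varphi$ on $s>0$ extend to elements of $\mathcal H$. On this pair of functions, and hence on the complexification,
$$\mathcal M=(\mathsf J-s)\partial_s+z^{-1}(b+\mathsf J)\mathsf P,\qquad
\mathsf J=\begin{bmatrix}0&-1\\1&0\end{bmatrix},\quad \mathsf P=\begin{bmatrix}1&0\\b&0\end{bmatrix}.$$
Note that $\mathsf P$ is a projection of rank one.

We need a classical fact about a linear system $h'=(\zeta-\zeta_0)^{-1}(m_0(\zeta)h+g(\zeta))$ with $m_0$ and $g$ holomorphic near $\zeta_0$.
\begin{quote}
(F) A solution on a segment ending at $\zeta_0$ which is $C^\infty$ up to $\zeta_0$ extends holomorphically to a neighborhood of $\zeta_0$.
\end{quote}
Indeed, its Taylor series is a formal solution, and formal power series solutions at such a point converge \cite[Ch.~4, Thm.~3.1]{CL55}. The difference from the sum of the series solves the homogeneous system and vanishes to infinite order. It is therefore zero, by Gronwall's inequality.

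\begin{lemma}\label{L:limit}
For all $b,\delta>0$, the spectrum of $L_{\infty,\ell}$ on $X_\delta$ in $\Re\lambda>-a$ is as follows.
\begin{enumerate}
\item[(i)] For $\ell=0$ there is the simple eigenvalue $1$, with eigenvector $kq_b$, and the eigenvalue $0$, of algebraic multiplicity two, with
$$L_b(iq_b)=0,\qquad L_b(\partial_bq_b)=iaq_b .$$
\item[(ii)] For $\ell=1,2$ there is only the simple eigenvalue $1-\ell/2$, with eigenvector $k^{1-\ell/2}q_b$.
\item[(iii)] For $\ell\ge3$ there is no spectrum.
\end{enumerate}
\end{lemma}

\begin{proof}
The relations at $\lambda=0$ follow by differentiating the limiting profile equation in the phase and in $b$. The vector $kq_b$ is represented by $\varphi=a(1+ib)/z$, and \eqref{E:M} gives $\mathcal M\varphi=\varphi$. It remains to bound the multiplicities.

Let $E\neq0$ be the generalized eigenspace of $L_b$ at a point $\lambda$ with $\Re\lambda>-a$. It is finite dimensional by Lemma \ref{L:perturb}. Let $\mathsf M$ be the restriction of $L_b$ to $E$, and let $\Phi(s):E\to\C^2$ be evaluation of $\varphi$ at $s$. Then $\mathcal M\Phi=\Phi\mathsf M$, and no nonzero vector is annihilated by all the $\Phi(s)$. Substituting $\Phi=h(\zeta)z^{-\mathsf M}$, with $\zeta=1/z$, gives the hypergeometric system
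\begin{equation}\label{E:hyper}
\big(1-\zeta(b+\mathsf J)\big)h'=(b+\mathsf J)(h\mathsf M-\mathsf Ph).
\end{equation}

The function $h$ is holomorphic in the disc with diameter $(0,1/b)$, which corresponds to $\Re s>0$. The only finite singular points of \eqref{E:hyper} are $\zeta=1/(b\pm i)$. They are simple poles of the coefficient matrix and lie on the boundary of the disc, where they correspond to $s=\pm i$. Since $h$ is smooth up to these points, (F) shows that they are removable. Continuation along rays from the center of the disc makes $h$ entire. For large $\zeta$ we have $|h'|\le C|h|/|\zeta|$, so $h=\sum_{j=0}^Jh_j\zeta^j$ is a polynomial, with $h_J\ne0$. Its coefficients satisfy
\begin{equation}\label{E:recursion}
(j+1)h_{j+1}=(b+\mathsf J)\big(h_j(j+\mathsf M)-\mathsf Ph_j\big).
\end{equation}
In particular $h_J(J+\mathsf M)=\mathsf Ph_J$, so $J+\mathsf M$ and $\mathsf P$ have a common eigenvalue. That is, $\lambda+J\in\{0,1\}$. In other words, the matching condition forces $1/(\Gamma(\lambda)\Gamma(\lambda-1))=0$. Since $a\le\frac12$, only $\lambda=1$ and $\lambda=0$ remain.

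Suppose $\lambda=1$. Then $J=0$ and $h_0\mathsf M=\mathsf Ph_0$, so $\Phi=z^{-\mathsf P}h_0$ and $h_0$ is injective. Since $\mathsf M$ is invertible, the range of $h_0$ lies in that of $\mathsf P$. Hence $\dim E\le1$.

Suppose $\lambda=0$. Then $J\le1$ and $h_1(1+\mathsf M)=\mathsf Ph_1$. Since $1+\mathsf M$ is invertible, $\mathsf Ph_1=h_1$, and then $h_1\mathsf M=0$. So $E_0=\ker h_1$ is invariant under $\mathsf M$ and has codimension at most one. On $E_0$, \eqref{E:recursion} gives $h_0\mathsf M=\mathsf Ph_0$, and $h_0$ is injective as before. Since $\mathsf M$ is nilpotent, $\mathsf Ph_0=\mathsf P^nh_0=h_0\mathsf M^n=0$ on $E_0$ for large $n$. Hence $\dim E_0\le1$ and $\dim E\le2$. This proves (i).

By \eqref{E:Ak} and \eqref{E:convinf}, multiplication by $k^{\ell/2}$ is an injective map $X_\delta\to X_{\delta/2}$ which intertwines $L_{\infty,\ell}$ with $L_b-\ell/2$. For $\ell\ge1$, an eigenvalue with $\Re\lambda>-a\ge-\frac12$ must therefore equal $1-\ell/2$ and be simple. This forces $\ell\le2$, in which case $k^{1-\ell/2}q_b\in D(A)$ is an eigenvector.
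\end{proof}

Regard $X_\delta$ as a real Banach space. By Lemmas \ref{L:perturb} and \ref{L:limit}, the range of $L_b$ is closed, has codimension one, and does not contain $\partial_bq_b$. Let $\pi_b$ be the real functional which annihilates this range and satisfies $\pi_b(\partial_bq_b)=1$. The functionals for different $\delta$ agree by restriction.

\begin{lemma}\label{L:solve}
We have $\mathfrak c(b):=\pi_b(q_b)\neq0$, and
$$\pi_b(r_b)=\mathfrak g(b):=\frac{b\,\big(1+a-(1+3a)b^2\big)}{1+b^2}.$$
\end{lemma}

\begin{proof}
Suppose $\mathcal M\varphi=F$. Multiply \eqref{E:M} by $-z(i+s)$ and take real parts. The function $Z=z\Re\varphi$ then solves
$$\mathcal DZ:=(1+s^2)Z'+(b-s)Z=z(\Im F-s\Re F)=:\mathcal TF .$$
Let $\mathcal R\subset X_\delta$ be the real subspace of elements whose representative $F$ satisfies $\mathcal TF\in\mathcal{DH}$. We have just seen that $\mathcal R$ contains the range of $L_b$.

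The element $q_b$ is represented by $F=1$, and $\mathcal T1=-sz$. If $\mathcal DZ=-sz$ with $Z\in\mathcal H$, then $Z$ is entire by (F). It has polynomial growth, so it is a polynomial, say of degree $n$. But $\mathcal DZ$ has degree $n+1$ if $n\ge2$, and degree at most one if $n\le1$. It never has degree two. Hence $q_b\notin\mathcal R$. It follows that $\mathcal R$ equals the range of $L_b$ and that $\mathfrak c(b)\ne0$.

We now compute modulo $\mathcal{DH}$. This space contains all polynomials of degree at most one, because $\mathcal D1=b-s$ and $\mathcal Ds=1+bs$. Let
$$\alpha_0=\frac{b^2-1}{1+b^2},\qquad\alpha_1=\frac{2b}{1+b^2},$$
so that $\mathcal D(\alpha_0+\alpha_1s)=z$. Then
\begin{align*}
0\equiv\mathcal D\big((\alpha_0+\alpha_1s)\log z\big)&=z\log z+\frac{(1+s^2)(\alpha_0+\alpha_1s)}z\\
&\equiv z\log z+\alpha_1s^2-\frac{1+b^2}z .
\end{align*}
The element $\partial_bq_b$ is represented by $F=a\alpha_1-\mu_b/z-ia\log z$, for which
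$$\mathcal TF\equiv-az\log z-a\alpha_1s^2\equiv-\frac{a(1+b^2)}{z}.$$
The element $r_b$ is represented by $F=i(m_1+im_2)s/z^2$, where $m_1+im_2=\mu_b(\mu_b+1)$. For it,
$$\mathcal TF=\frac{m_1s+m_2s^2}z\equiv-\frac{b(m_1-bm_2)}z .$$
Since $m_1-bm_2=a(1+a-(1+3a)b^2)$, we conclude that $r_b-\mathfrak g(b)\partial_bq_b\in\mathcal R$.
\end{proof}

The only positive zero of $\mathfrak g$ is $b_*$, and
\begin{equation}\label{E:gprime}
\mathfrak g'(b_*)=-\frac{(1+a)(1+3a)}{1+2a}=-\frac{p(p+2)}{p^2-1}.
\end{equation}

\section{Existence of outgoing profiles}\label{S:exist}

Here we prove Theorem \ref{T:exist}, working in $X_3$. Let $\mathcal N_d(q)$ be the polynomial $|q|^{p-1}q$ formed with $*_d$ products. We seek $q$ and a real number $\beta$ such that
\begin{equation}\label{E:free-exponent}
(A-\mu_b-\beta)q+i\mathcal N_d(q)=0 .
\end{equation}

Put $q_{b,d}=G_dq_b$ and $r_{b,d}=G_dr_b$. These and each of their $b$ derivatives converge in $X_3$ to $q_b$, $r_b$ and the corresponding derivatives, uniformly for $b$ in compact subsets of $(0,\infty)$. By \eqref{E:G}, $\J_dq_{b,d}$ is exactly $Q_b(|y|^2/2d)$. So \eqref{E:Aradial} gives
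$$(A-\mu_b)q_{b,d}+i\mathcal N_d(q_{b,d})=\eps r_{b,d}.$$
In particular $q_{b,d}$ and its $b$ derivatives lie in $D(A)$. Let $L_{b,d}$ be the radial linearization at $q_{b,d}$, with $\mu=\mu_b$. For $q=q_{b,d}+w$, equation \eqref{E:free-exponent} reads
\begin{equation}\label{E:fixed}
L_{b,d}w-\beta q_{b,d}=-\eps r_{b,d}+\mathcal P_{b,d}(w,\beta).
\end{equation}
Here $\mathcal P_{b,d}$ is a polynomial with no constant or linear terms. Its coefficients and their $b$ derivatives are bounded uniformly in $d$.

To remove the phase invariance, we take $w$ in
$$\mathcal Y=\Big\{w\in D(A):\ \Im\Big(\overline{Q_{b_*}(0)}\int w\,dk\Big)=0\Big\}.$$
If $I$ is a small interval around $b_*$, then $iq_b\notin\mathcal Y$ for $b\in I$. By Lemmas \ref{L:limit} and \ref{L:solve}, the map
$$\mathcal L_b:\mathcal Y\times\R\to X_3,\qquad (w,\beta)\mapsto L_bw-\beta q_b$$
is an isomorphism. This is the point of freeing the exponent: the term $\beta q_b$ supplies the direction missing from the range of $L_b$.

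By Lemma \ref{L:perturb}(ii), the operator on the left of \eqref{E:fixed} converges in norm to $\mathcal L_b$. The convergence is uniform on $I$, since these operators are uniformly Lipschitz in $b$. For large $d$, the contraction mapping principle therefore gives a unique small solution $(w,\beta)$ of \eqref{E:fixed}. It is smooth in $b$ and of size $O(\eps)$. Differentiating \eqref{E:fixed} shows that its first two $b$ derivatives are also $O(\eps)$.

Dividing \eqref{E:fixed} by $\eps$, we find $\eps^{-1}(w,\beta)\to-\mathcal L_b^{-1}r_b$. Applying $\pi_b$ identifies the limit of $\beta/\eps$, and the bound on second derivatives upgrades the convergence to
\begin{equation}\label{E:beta}
\frac{\beta}{\eps}\longrightarrow\frac{\mathfrak g}{\mathfrak c}\qquad\text{in }C^1(I).
\end{equation}
The function $1/\mathfrak c$ is smooth, being the second component of $-\mathcal L_b^{-1}\partial_bq_b$. By \eqref{E:gprime} we may shrink $I$ so that $(\mathfrak g/\mathfrak c)'$ does not vanish on it. For large $d$, the function $\beta$ is then strictly monotone and has opposite signs at the endpoints of $I$. It has exactly one zero $b_d$, and $b_d\to b_*$. Taking $Q=\J_dq$ proves Theorem \ref{T:exist}. \qed

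From now on $q$ is the solution at $b=b_d$, and $\dot q$ is the $b$ derivative of $q_{b,d}+w$ there. The operators $L_{d,\ell}$ are formed from $q$ and $\mu_{b_d}$, and their limits from $q_{b_*}$ and $\mu_{b_*}$. We have $q\to q_{b_*}$ and $\dot q\to\partial_bq_b|_{b=b_*}$ in $X_3$. Differentiating \eqref{E:free-exponent} and using \eqref{E:beta} gives
\begin{equation}\label{E:qdot}
L_{d,0}\,\dot q=\big(ia+\beta'(b_d)\big)q,\qquad \frac{\beta'(b_d)}\eps\to\frac{\mathfrak g'(b_*)}{\mathfrak c(b_*)} .
\end{equation}

\section{Asymptotic calculation of $\lambda_0$ and $\lambda_2$}\label{S:eigen}

In this section we locate the spectrum of every $L_{d,\ell}$ in $\Re\lambda\ge-a/2$. We apply Lemma \ref{L:perturb} with $\delta\in\{\frac12,1,2\}$. Part (iii) disposes of all but finitely many $\ell$. For the others, part (ii) shows that the spectrum lies in small discs around the eigenvalues of Lemma \ref{L:limit}. The Riesz projections of these discs converge in norm, so their ranks are preserved.

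The functions in \eqref{E:symmetry} lie in $\An_2$. For $\Lambda Q$ this follows from $\Lambda Q=i\Delta Q+i|Q|^{p-1}Q$. They are nonzero, since $Q(0)\ne0$ and $Q$ vanishes at infinity. Hence, for large $d$, the complete list of eigenvalues in $\Re\lambda\ge-a/2$, with algebraic multiplicity, is
\begin{equation}\label{E:list}
\begin{aligned}
&\ell=0:\ \ 1,\ 0,\ \lambda_0; &\qquad&\ell=1:\ \ \tfrac12;\\
&\ell=2:\ \ \lambda_2; &&\ell\ge3:\ \ \text{none}.
\end{aligned}
\end{equation}
Here $\lambda_0,\lambda_2\to0$. Both are real, because the spectrum is symmetric under conjugation. They do not depend on $\delta$, since generalized eigenvectors in $X_2$ also belong to the larger spaces.

\begin{lemma}\label{L:lambda0}
We have $\lambda_0=\eps\,(\mathfrak g'(b_*)+o(1))$.
\end{lemma}

\begin{proof}
Let $\Pi_d$ be the rank two Riesz projection of $L_{d,0}$ for the disc around $0$. For large $d$ its range has the basis $iq$, $\Pi_d\dot q$, which converges to $iq_{b_*}$, $\partial_bq_b|_{b=b_*}$. Let $\pi^0_d(f)$ be the coefficient of $\Pi_d\dot q$ in $\Pi_df$. Since $L_{d,0}(iq)=0$, the matrix of $L_{d,0}$ in this basis is triangular, and
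$$\pi_d^0(L_{d,0}f)=\lambda_0\pi_d^0(f).$$
Also $\pi_d^0\to\pi_{b_*}$ in norm. Taking $f=\dot q$ and using \eqref{E:qdot}, we get $\lambda_0=\beta'(b_d)\pi_d^0(q)$. Since $\pi_d^0(q)\to\mathfrak c(b_*)$, the lemma follows.
\end{proof}

The eigenvalue $\lambda_2$ is of second order in $\eps$. Comparing its eigenfunction with the translation mode allows us to find it without expanding $Q$.

\begin{lemma}\label{L:lambda2}
We have $\lambda_2=-\eps^2\big((1+a)(1+2a)+o(1)\big)$.
\end{lemma}

\begin{proof}
For $Y$ of degree $\ell$ and a smooth radial function $g$,
\begin{equation}\label{E:shift}
L(Yg)=Y\big(Lg+i\ell\eps\,\partial_sg-\tfrac\ell2g\big).
\end{equation}
Let $h\in X_2$ be the image of $q_{b_*}$ under the Riesz projection of $L_{d,2}$ at $\lambda_2$. By Lemma \ref{L:limit}(ii), $h\to q_{b_*}$ in $X_2$. By \eqref{E:Bochner}, the eigenfunctions for $\ell=1$ and $\ell=2$ are real multiples of $Y\J_df_\ell$, where
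$$f_1=a^{-1}T_{d+2}(kq),\qquad f_2=a^{-1}T_{d+4}(kh).$$
Both converge in $X_{3/2}$ to $e:=kq_{b_*}/a$. By \eqref{E:shift} and \eqref{E:B},
\begin{equation}\label{E:two}
(L_{d,0}-1)f_1=-\eps B_df_1,\qquad (L_{d,0}-1)f_2=-2\eps B_df_2+\lambda_2f_2
\end{equation}
in $X_1$.

Let $\pi_d^1$ be the real functional on $X_{1/2}$ which annihilates the range of $L_{d,0}-1$ and satisfies $\pi_d^1(e)=1$. It converges in norm to the corresponding functional $\pi^1$ for $d=\infty$. Multiply $f_1$ and $f_2$ by real factors tending to one so that $\pi^1_d(f_1)=\pi_d^1(f_2)=1$. Then \eqref{E:two} gives
\begin{equation}\label{E:pairings}
\pi_d^1(B_df_1)=0,\qquad \lambda_2=2\eps\,\pi_d^1(B_df_2).
\end{equation}
Passing to the limit, $\pi^1(B_\infty e)=0$ and $\lambda_2=o(\eps)$.

Now put $u_d=(f_2-f_1)/\eps$. Then $\pi_d^1(u_d)=0$, and
$$(L_{d,0}-1)u_d=B_df_1-2B_df_2+\eps^{-1}\lambda_2f_2\longrightarrow-B_\infty e\quad\text{in }X_1 .$$
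The reduced resolvents at the simple eigenvalue $1$ are Cauchy integrals of the resolvents, so they converge in norm on $X_1$. Hence $u_d\to u$ in $X_1$, where $(L_{b_*}-1)u=-B_\infty e$. By \eqref{E:pairings},
\begin{equation}\label{E:second}
\frac{\lambda_2}{2\eps^2}=\pi_d^1(B_du_d)\longrightarrow\pi^1(B_\infty u).
\end{equation}

It remains to evaluate the limit. Write $b=b_*$ and $\mu=\mu_{b_*}$, and identify elements of $X_\delta$ with their representatives $\varphi$, as in \S\ref{S:limit}. Then $e=(1+ib)/z$, and $B_\infty(c/z)=-i(1+\mu)c/z^2$ for $c\in\C$. From \eqref{E:M},
\begin{equation}\label{E:range}
(\mathcal M-1)\frac iz=\frac{1-ib}{z^2},\qquad (\mathcal M-1)(e\log z)=\frac{i(1+b^2)}{z^2}-e .
\end{equation}
Applying $\pi^1$ to these two identities gives
$$\pi^1\Big(\frac c{z^2}\Big)=\frac{\Im c+b\Re c}{1+b^2},\qquad c\in\C .$$
The relation $1+a=(1+3a)b^2$ implies $(1+\mu)(1+ib)=b(1+2a)(b+i)$, and so
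$$B_\infty e=b(1+2a)\,\frac{1-ib}{z^2}.$$
By \eqref{E:range}, $u=-b(1+2a)\,i/z$ up to a real multiple of $e$. That multiple does not contribute to \eqref{E:second}, because $\pi^1(B_\infty e)=0$. Since $B_\infty(i/z)=(1+\mu)/z^2$, we obtain
$$\pi^1(B_\infty u)=-\frac{b^2(1+2a)^2}{1+b^2}=-\frac{(1+a)(1+2a)}2 .\qedhere$$
\end{proof}

With $\eps=2/d$ and \eqref{E:gprime}, the two lemmas give \eqref{E:small}. We choose $d_0$ so large that all of the above holds for $d\ge d_0$, and that $-a/2<\lambda_0<\lambda_2<0$.

\section{Stability of the blow-up}\label{S:stability}

We now fix $d\ge d_0$ and prove Theorems \ref{T:spectrum} and \ref{T:stable}. Constants may depend on $d$. However, since $q$ is bounded in $X_3$ uniformly in $d$, there is a number $M=M(p)$ with
$$\|V_1\|_{\W_0}+\|V_2\|_{\W_0}\le M .$$
Set $N_0=8(M+1)$ and let $N\ge N_0$.

We use two standard facts about strongly continuous semigroups \cite[Cor.~IV.2.11, Prop.~IV.2.12, Thm.~V.3.1]{EN00}. First, a compact perturbation of the generator does not change the essential growth bound $\omega_{\rm ess}$. Second, for $\omega>\omega_{\rm ess}$, the spectrum in $\Re\lambda\ge\omega$ consists of finitely many eigenvalues of finite algebraic multiplicity, and on the complementary spectral subspace the semigroup is $O(e^{\omega\tau})$.

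\begin{lemma}\label{L:essential}
The essential growth bound of $e^{\tau L}$ on $\W_N$ is at most $-a$. Every generalized eigenfunction with $\Re\lambda>-a$ belongs to $\An_2$.
\end{lemma}

\begin{proof}
Put $K'=K(1-\chi_\rho)$ and $\tilde L=A-\mu+K'$. For $|\xi|>\rho$,
$$1+|\xi+\xi'|\le(1+|\xi|)\Big(1+\frac{|\xi'|}{1+\rho}\Big).$$
By dominated convergence, for large $\rho$ we have
$$\|K'v\|_{\W_N}\le(M+1)\|(1-\chi_\rho)v\|_{\W_N}.$$
Also $K$ is bounded on $\An_2$. Thus \eqref{E:tailW} and \eqref{E:tailA} show that, for large $\rho$,
$$\int_0^\infty\|K'e^{\tau A}v\|\,d\tau\le\tfrac12\|v\|$$
in both $\W_N$ and $\An_2$. The same bound holds with $e^{\tau A}$ replaced by $e^{a\tau}e^{\tau(A-\mu)}$, which differs from it by a constant phase.

Let $F(\tau)=\int_0^\tau e^{a\tau'}\|K'e^{\tau'\tilde L}v\|\,d\tau'$. Duhamel's formula gives
$$F\le\tfrac12\|v\|+\tfrac12F,\qquad e^{a\tau}\|e^{\tau\tilde L}v\|\le\|v\|+F(\tau).$$
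Hence $\|e^{\tau\tilde L}\|\le2e^{-a\tau}$ on both spaces.

The difference $L-\tilde L=K\chi_\rho$ is compact on $\W_N$, because the translates of $\hat V_1$ and $\hat V_2$ by vectors in a closed ball form a compact set. This proves the first claim.

The operator $K\chi_\rho$ also maps $\W_N$ into $\An_2$. If $v\in\W_N$ and $(\lambda-L)v=g\in\An_2$ with $\Re\lambda>-a$, then
$$v=\int_0^\infty e^{-\lambda\tau}e^{\tau\tilde L}(g+K\chi_\rho v)\,d\tau\in\An_2 .$$
Induction along a Jordan chain proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:spectrum}]
By Lemma \ref{L:essential}, the spectrum in $\Re\lambda\ge-a/2$ consists of eigenvalues whose generalized eigenfunctions lie in $\An_2$. Choose an orthonormal basis $\{Y\}$ of real spherical harmonics. The $Y$ component of $v\in\An_2$ is $\J_d^Yh_Y$ for some $h_Y\in X_2$. The map $v\mapsto h_Y$ is bounded and intertwines $L$ with $L_{d,\ell}$, and $v=0$ if every $h_Y$ vanishes. So each generalized eigenspace of $L$ is the direct sum, over $Y$, of the images under $\J_d^Y$ of those of $L_{d,\ell}$. The theorem now follows from \eqref{E:list} and Lemmas \ref{L:lambda0} and \ref{L:lambda2}.
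\end{proof}

\begin{proof}[Proof of Theorem \ref{T:stable}]
We use the Lyapunov--Perron method and remove the symmetry modes by adjusting parameters, as in \cite{Don11}. All norms are in $\W_N$. Let $P$ be the Riesz projection onto
$$U=\operatorname{span}_\R\{\Lambda Q,\partial_1Q,\dots,\partial_dQ,iQ\},$$
and fix $\gamma'\in(\gamma,|\lambda_2|)$. By Theorem \ref{T:spectrum} and Lemma \ref{L:essential}, for $\tau\ge0$,
$$\|e^{\tau L}(1-P)\|\le Ce^{-\gamma'\tau},\qquad\|e^{-\tau L}P\|\le C .$$
With $v=Q+w$, equation \eqref{E:flow} becomes $\partial_\tau w=Lw+\mathcal N(w)$. Here $\mathcal N$ is a polynomial on the algebra $\W_N$ with no constant or linear terms. For small $w_0$, consider
\begin{multline}\label{E:LP}
w(\tau)=e^{\tau L}(1-P)w_0+\int_0^\tau e^{(\tau-\tau')L}(1-P)\mathcal N(w(\tau'))\,d\tau'\\
-\int_\tau^\infty e^{(\tau-\tau')L}P\mathcal N(w(\tau'))\,d\tau' .
\end{multline}
The right side is a contraction on a small ball for the norm $\sup_{\tau\ge0}e^{\gamma\tau}\|w(\tau)\|$. Its fixed point depends continuously on $w_0$, satisfies $\|w(\tau)\|\le Ce^{-\gamma\tau}\|w_0\|$, and is a mild solution of the equation for $w$. It has $w(0)=w_0$ exactly when
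$$\Psi(w_0):=Pw_0+\int_0^\infty e^{-\tau'L}P\mathcal N(w(\tau'))\,d\tau'=0 .$$
The map $\Psi$ is continuous, takes values in $U$, and satisfies $\Psi(w_0)=Pw_0+O(\|w_0\|^2)$.

For small $\mathbf p=(T-1,x_*,\theta)\in\R^{d+2}$, put
$$w_0^{\mathbf p}(y)=e^{-i\theta}T^\mu\psi_0(x_*+\sqrt T\,y)-Q(y).$$
Dilations, translations and phase rotations are strongly continuous on $\W_N$, and $Q$ lies in the domains of their generators. Hence $w_0^{\mathbf p}$ is continuous in $\mathbf p$, and
$$w_0^{\mathbf p}=D\mathbf p+o(|\mathbf p|)+O(\eta),\qquad D\mathbf p=(T-1)\Lambda Q+x_*\cdot\nabla Q-i\theta Q,$$
where the $o(|\mathbf p|)$ term does not depend on $\psi_0$. The map $D:\R^{d+2}\to U$ is an isomorphism. If $C_1$ is large and $\eta$ is small, the continuous map
$$\mathbf p\mapsto\mathbf p-D^{-1}\Psi(w_0^{\mathbf p})$$
sends the ball $|\mathbf p|\le C_1\eta$ into itself. By Brouwer's theorem, $\Psi(w_0^{\mathbf p})=0$ for some $\mathbf p$ in this ball.

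For this $\mathbf p$, undo the change of variables \eqref{E:variables}, the translation and the phase rotation. The solution of \eqref{E:LP} then gives a solution $\psi\in C([0,T);\W_N)$ of \eqref{E:NLS} with data $\psi_0$. By uniqueness it is the solution in the statement, and it has the asserted form. Moreover
$$(T-t)^a\|\psi(t)\|_{L^\infty}\to\|Q\|_{L^\infty}>0,$$
so it blows up at time $T$.

Finally, for $r>N+\frac d2$ the space $H^r$ embeds continuously in $\W_N$, and $C_c^\infty$ is dense in $\W_N$. Thus $\{\psi_0\in H^r:\|\psi_0-Q\|_{\W_N}<\eta_0\}$ is open in $H^r$ and contains functions in $C_c^\infty$. For such data the solution stays in $H^r$ on $[0,T)$, because its $L^\infty$ norm is locally bounded there.
\end{proof}

\end{document}
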